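\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{mathptmx}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\renewcommand{\H}{\mathbb H}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{The Betti numbers of symplectic Calabi--Yau six-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $p\geq1$ and every even $q\geq0$ we construct a simply-connected compact symplectic six-manifold with $c_1=0$, $b_2=p$ and $b_3=q$. No other pairs are possible. With an arbitrary finitely presented fundamental group we realise all but finitely many pairs in an explicit quadrant, and in particular every even Euler characteristic. The latter examples come from twistor spaces of hyperbolic orbifolds, by resolving some singular curves and smoothing the others. The simply-connected examples come from $T^4$-fibrations over a sphere of zero area.
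\end{abstract}

\section{Overview}

Call a compact connected symplectic manifold \emph{Calabi--Yau} if $c_1=0$ in integral cohomology. In dimension four such manifolds have bounded Betti numbers \cite{B,Li}. Fine and Panov \cite{FP} showed that in dimension six every finitely presented group occurs as a fundamental group, and that $b_2$ and $b_3$ can at the same time be made to exceed any given bound. The aim of this article is to prescribe $b_2$ and $b_3$ exactly. There are two evident constraints: $b_2$ is positive and $b_3$ is even.

\begin{theorem}\label{main}
Let $K$ be a finite connected 2-complex with fundamental group $G$. Among the pairs of integers $(p,q)$ with
\[
p\geq 2b_2(K)+1,\qquad q\geq 2b_1(K),\qquad q\text{ even},
\]
all but finitely many occur as $(b_2,b_3)$ of a symplectic Calabi--Yau 6-manifold with fundamental group $G$.
\end{theorem}

Thus, for any finitely presented $G$, every pair with $p$ and $q$ large and $q$ even occurs, and either Betti number can be held fixed while the other tends to infinity. Moreover every even integer occurs as the Euler characteristic. This determines, for each $G$, all possible Chern numbers when $c_1=0$.

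For the trivial group a second construction removes the exceptions and gives the complete answer.

\begin{theorem}\label{simply}
For every $p\geq1$ and every even $q\geq0$ there is a simply-connected symplectic Calabi--Yau 6-manifold with $b_2=p$ and $b_3=q$. When $p=1$ there are infinitely many homotopy types of such manifolds for each $q$.
\end{theorem}

In particular, infinitely many of these manifolds have the rational cohomology of $\C\mathbb P^3$.

The proof of Theorem \ref{main} starts, as in \cite{FP}, from the twistor space of a hyperbolic 4-orbifold, which is a symplectic Calabi--Yau orbifold singular along curves. Fine and Panov resolve all of these curves, and each one adds to $b_2$. We show in \S\ref{desing} that they can also be smoothed, which leaves $b_2$ alone and adds to $b_3$. The orbifolds of \S\ref{orbifolds} are flexible enough for the two effects to be tuned independently.

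For Theorem \ref{simply} we build, in \S\ref{fibrations}, a $T^4$-fibration over $S^2$ with four toric degenerations. Its base is given zero area, so that certain sections collapse to nodes, and we replace the nodes by Lagrangian 3-spheres. Independent nodes lower $b_2$, while relations between nodes raise $b_3$. The count is made in \S\ref{topology}.

Several families of simply-connected examples were known. Smith, Thomas and Yau \cite{STY} obtained $b_3=2$ and $2\leq b_2\leq25$ by conifold transitions. Fine and Panov found the first provably non-K\"ahler example \cite{FP0}, and then examples with $b_3=0$ and $b_2$ unbounded \cite{FP}. Other constructions, with various fundamental groups, appear in \cite{Ah,BK,TY,Wu}. We know of no earlier simply-connected family with $b_2$ bounded and $b_3$ unbounded.

We use a number of existing ideas. The symplectic form on the twistor space is Reznikov's \cite{Re}. Thickening a 2-complex with 120-cells and doubling is the method of Panov and Petrunin \cite{PP}; we give a version which controls the homology and the singular locus. Smoothings of $\C^3/\Z_2^2$ were studied in complex geometry by Vafa and Witten \cite{VW} and by Joyce \cite{J}. The toric degenerations are Mumford's \cite{M}. Our fibrations are modelled on Schoen's fibre products \cite{Sch} and on the Horrocks--Mumford quintic \cite{HM}, whose nodes are contracted sections. The replacement of a node by a Lagrangian sphere is from \cite{STY}.

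\section{From polytopes to twistor spaces}\label{orbifolds}

\subsection{Patterns}

By a \emph{polytope} we mean a compact convex union of cells in the tiling of $\H^4$ by right-angled 120-cells. Its 3-faces are called \emph{facets} and its 2-faces simply \emph{faces}. Two standard properties of compact right-angled polytopes will be used (see \cite{Davis}). Pairwise adjacent facets have a common point, so there are at most four of them. Also, the common neighbours of two distinct non-adjacent facets are pairwise adjacent.

\begin{definition}
A \emph{pattern} on a polytope $P$ is a set $\mathcal C\subset\Z_2^N$ together with, for each $c\in\mathcal C$, a colouring of the facets of $P$ by basis vectors of $\Z_2^N$. We require that if $F$ has colour $e$ at $c$, then $c+e\in\mathcal C$, and $F$ and its neighbours have the same colours at $c+e$ as at $c$.
\end{definition}

Take a copy $P_c$ of $P$ for each $c\in\mathcal C$, and glue $P_c$ to $P_{c+e}$ along the facets of colour $e$. The result $O$ will always be connected. The definition gives an action of the reflection group of $P$ on $\mathcal C$, and $O=\H^4/\Gamma$ with $\Gamma$ the stabiliser of an element. It is oriented, because every gluing changes the parity of $c$. The orbifold group of a point is generated by the products of reflections in two facets of the same colour through that point. In particular the underlying space of $O$ is a manifold. Fundamental groups and Betti numbers always refer to underlying spaces.

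\subsection{The singular curves}\label{curves}

Let $Y\to O$ be the twistor space. We need the following facts from \cite[\S\S2, 4.2, 4.4]{FP}. It is a symplectic 6-orbifold with trivial canonical bundle, locally modelled on $\C^3/\Z_2^2$, where the group changes an even number of signs. One has $\pi_1(Y)=\pi_1(O)$, and $H^*(Y;\R)$ is free over $H^*(O;\R)$ on $1$ and $[\omega]$. Hence
\begin{equation}\label{bettiY}
b_2(Y)=b_2(O)+1,\qquad b_3(Y)=2b_1(O).
\end{equation}

The singular locus of $Y$ is a union of real surfaces, which we call \emph{curves}. They meet in threes at the $\Z_2^2$-points, which we call \emph{triple points}. The fixed set in the twistor space of a central symmetry of $\H^4$ is a fibre, and that of a half-turn consists of two lifts of its axis plane, one for each orientation. So there are two kinds of curve.
\begin{enumerate}
\item \emph{Vertical curves} are the fibres over vertices whose four facets have one colour, or two colours twice each. They carry three and two triple points respectively, one for each way of splitting the four facets into two monochrome pairs and, in the second case, each of the two poles.
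\item \emph{Horizontal curves} lie over the \emph{monochrome} faces $f$, those whose two facets have the same colour. Such a face is shared by two copies of $P$, which we may use to index its two orientations. The curve is then obtained by gluing the polygons $f\subset P_c$ along their sides, according to the colours of the facets which cut out these sides.
\end{enumerate}
In the double of a polytope, for example, each face gives one sphere. (The two lifts are exchanged by $\Gamma$, so our count differs from that in \cite[\S4.4]{FP}.) Each triple point lies on one vertical and two horizontal curves. The latter are distinct, since the folding map from $O$ to the 120-cell sends them to different faces.

For a curve $C$ of genus $g(C)$ with $k(C)$ triple points, put
\[
d(C)=2g(C)-2+k(C).
\]
Vertical curves have $d\geq0$. Horizontal curves are hyperbolic 2-orbifolds whose cone points are the triple points, so they have $d>0$.

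\subsection{An orbifold with given fundamental group}

\begin{lemma}\label{polytope}
For each $n$ there is a polytope $P$ and a set $\Lambda$ of its facets such that:
\begin{enumerate}
\item the adjacency graph of $\Lambda$ is a complete graph on vertices $F_1,\dots,F_n$ with every edge subdivided at least once;
\item the neighbours in $\Lambda$ of any facet outside $\Lambda$ are pairwise adjacent.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a base cell. Each wall of the tiling bounds a half-space not containing this cell, and so determines an open round ball in the sphere at infinity. Two such balls which are not nested either meet orthogonally or have disjoint closures. Every point at infinity lies in arbitrarily small such balls. Thus a finite family with no nested pair can be completed, by adding arbitrarily small balls, to a finite cover of the sphere with no nested pair. Removing the corresponding half-spaces leaves a polytope. Its facets correspond to the balls, and are adjacent exactly when the balls overlap; to see this, project the centre of the base cell onto a wall or onto the intersection of two walls.

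Start with $n$ balls with disjoint closures, and join each pair by an arc in their complement, the arcs being disjoint. Complete to a cover by very small balls. For each arc, keep a shortest chain between its two ends made of small balls meeting that arc. Together with the first $n$ balls this gives $\Lambda$. Now complete $\Lambda$ to a cover by balls so small that none meets two disjoint members of $\Lambda$.
\end{proof}

A \emph{port} of a pattern is a facet of some $P_c$ which is a single dodecahedron of the tiling and has the same colour as its twelve neighbours.

\begin{proposition}\label{seed}
For every finite connected 2-complex $K$ there is a pattern with a port whose orbifold $O_K$ has $\pi_1(O_K)=\pi_1(K)$ and $b_2(O_K)=2b_2(K)$, and all of whose singular curves have genus zero.
\end{proposition}

\begin{proof}
Up to homotopy $K$ is simplicial, and then its cubical subdivision is a subcomplex of a cube $[0,1]^{n-1}$. Attach one extra edge in an $n$th direction, with free end $v_0$. Regard the vertices of $K$ as elements of $\Z_2^n$, with basis $e_1,\dots,e_n$. Let $\mathcal C=K^{(0)}\times\Z_2$, the last factor being generated by $e_0$.

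Take $P$ from Lemma \ref{polytope}, and colour it as follows over a vertex $v$. The facet $F_i$ has colour $e_i$ if $K$ contains the edge at $v$ in direction $i$. The interior members of the chain from $F_i$ to $F_j$, where $i<j$, have colour $e_i$ if $K$ contains the square at $v$ in directions $i,j$. All other facets have colour $e_0$. This is a pattern, because moving in direction $i$ or $j$ does not change the square in question.

The orbifold $O_K$ is the double of the manifold $W$ formed by the $P_c$ with last coordinate zero. There is a handle decomposition of $W$ dual to these polytopes, the glued facets and the interior faces. It has no higher handles, since $\Lambda$ contains no triangles. Its spine is $K$, with each square divided into a smaller square and some bigons. So $O_K=\partial(W\times[0,1])$ has fundamental group $\pi_1(K)$ and Euler characteristic $2\chi(K)$. This gives $b_2(O_K)=2b_2(K)$.

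Let $f$ be a monochrome face. The members of $\Lambda$ which cut out sides of $f$ are pairwise adjacent. This follows from part 2 of the lemma if one of the two facets containing $f$ is outside $\Lambda$, and otherwise there are no such members. Hence the curve over $f$ is the double of a disc, made of at most four copies of $f$ glued around one side or one vertex.

Finally, take a cell of $P$ separated from the base cell by as many walls as possible. Those of its facets which are interior to $P$ separate it from the base cell, so they are pairwise adjacent and number at most four. At most one further facet lies in $F_n$. Since $5\cdot13<120$, some facet of the cell is neither equal nor adjacent to any of these five. Over $v_0$ it is a port.
\end{proof}

\subsection{Connected sums and three blocks}\label{blocks}

Slitting an orbifold along a port produces a totally geodesic boundary, a doubled dodecahedron. Gluing two slit orbifolds gives a hyperbolic orbifold $O\#O'$, topologically the connected sum. After relabelling $O'$ by a symmetry of the 120-cell, the sum still folds onto the 120-cell, and the properties in \S\ref{curves} continue to hold.

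Write $n$ for the number of singular curves, $g$ for the sum of their genera and $T$ for the number of triple points. On each side of a sum, the $20$ vertical curves, $12$ horizontal curves and $60$ triple points over the port disappear. The curves over the $30$ faces transverse to the port are joined by connected sums to their counterparts on the other side. If $O'$ comes from a pattern, its $30$ curves are distinct. Hence attaching $O'$ adds
\[
n(O')-94,\qquad g(O'),\qquad T(O')-120
\]
to $n$, $g$ and $T$. We use three blocks.

The block $O_1$ is the double of the 120-cell, which has $600$ vertices and $720$ faces.

The block $O_2$ is the double of the union of the four cells around a pentagon. This polytope has $4(600-35)=2260$ vertices and $4\cdot101+2\cdot12+5=433$ facets. By Euler's formula it has $2693$ faces.

The block $O_3$ is given by $\mathcal C=\Z_2^2$ and a fixed black and white colouring of the 120-cell. Choose adjacent facets $A,A'$ and let $E_1,\dots,E_5$ be their common neighbours in cyclic order. The white facets are $A,A',E_1,E_2,E_4$. Among them $8$ pairs, $5$ triples and one quadruple have a common point. So the numbers $v_j$ of vertices on exactly $j$ white facets satisfy
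\[
v_4=1,\quad v_3+4v_4=10,\quad v_2+3v_3+6v_4=40,\quad v_1+2v_2+3v_3+4v_4=100,
\]
whence $(v_0,\dots,v_4)=(531,46,16,6,1)$. There are $2\cdot532+16=1080$ vertical curves and $6\cdot532+2\cdot16=3224$ triple points.

There are $720-(60-16)=676$ monochrome faces. Over each lie two spheres, one sphere or one torus, according as the colours of its sides change $0$, $2$ or $4$ times. The total number of changes is $3(v_1+v_3)=156$, so the horizontal curves have total Euler characteristic $4\cdot676-156=2548$. Four changes require two non-adjacent white sides, say $E_4$ and $E_1$. Their common neighbours are $A,A',E_5$, so the face must be $A\cap A'$. Hence there is exactly one torus.

We collect the results, writing $h=4(T-120)-3(n-g-94)$.
\[
\begin{array}{c|ccc|cc}
 & n & g & T & n-94 & h\\ \hline
O_1 & 1320 & 0 & 1800 & 1226 & 3042\\
O_2 & 4953 & 0 & 6780 & 4859 & 12063\\
O_3 & 2355 & 1 & 3224 & 2261 & 5636
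\end{array}
\]
The relevant arithmetic is
\begin{equation}\label{gcd}
\gcd(1226,4859)=1,\qquad \gcd(3042,12063,5636)=1.
\end{equation}
Each block is homeomorphic to $S^4$; for $O_3$ this is because the white facets form a ball. Each has two disjoint ports, so blocks can be attached in a chain. In $O_1$ we always use two opposite facets.

\section{Resolving and smoothing the twistor space}\label{desing}

In this section $Y$ is any compact symplectic 6-orbifold with trivial canonical bundle, locally modelled on $\C^3/\Z_2^2$, in which three distinct curves meet at each triple point. We call such an orbifold \emph{admissible} and write $S$ for its singular locus.

\subsection{Resolving one curve}

Choose equivariant Darboux coordinates at the triple points. Give each curve $C$ a complex structure, and split its normal orbi-bundle into two Hermitian line bundles with connections, all standard near the triple points. The splitting exists because $\C\mathbb P^1$ is simply connected. With $z_1,z_2$ the fibre variables,
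\begin{equation}\label{normal}
\omega|_C+dd^c\big(|z_1|^2+|z_2|^2\big)
\end{equation}
is K\"ahler near the zero section. Weinstein's neighbourhood theorem, in the relative form of \cite[\S3.3]{FP}, identifies this model with a neighbourhood of $C$, compatibly with the Darboux coordinates. Thus $\omega$ is K\"ahler on a neighbourhood $U$ of $S$.

\begin{proposition}\label{resolve}
For each curve $C$ there is an admissible orbifold $Y_C$ whose singular curves are the other curves of $Y$, and whose triple points are those not on $C$. It has
\[
\pi_1(Y_C)=\pi_1(Y),\qquad b_2(Y_C)=b_2(Y)+1,\qquad b_3(Y_C)=b_3(Y)+2g(C).
\]
\end{proposition}

\begin{proof}
Blow up $C$. Near a triple point, with $C$ the $z_3$-axis, a typical chart is $(z_1/z_2,z_2^2,z_3)$, modulo the involution which changes the signs of the first and last coordinates. So the triple point disappears, and $dz_1\wedge dz_2\wedge dz_3$ extends without zeros.

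Put $r=|z_1|^2+|z_2|^2$. In (\ref{normal}) replace $r$ by an increasing, strictly convex function of $\log r$ which equals $r$ for $r\geq\epsilon$ and equals $a\log r+r^2+\text{const}$ near $r=0$, with $a>0$. The resulting curvature term along $C$ is $O(\epsilon)$, so for small $\epsilon$ this is a K\"ahler form on the blow-up.

The exceptional set $E$ is topologically an $S^2$-bundle over $C$, so $\pi_1$ is unchanged by van Kampen's theorem. Pull-back on real cohomology is injective by Poincar\'e duality, and its cokernel is $H^*(E)/H^*(C)$.
\end{proof}

\subsection{Smoothing the remaining curves}

\begin{proposition}\label{smooth}
Let $Y$ be admissible with $T$ triple points. Suppose that every curve has $d\geq0$, and that every curve with $d=0$ has a triple point at which the other two curves have $d>0$. Then there is a symplectic Calabi--Yau manifold $X$ with $\pi_1(X)=\pi_1(Y)$, $b_2(X)=b_2(Y)$ and
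\[
b_3(X)=b_3(Y)+8T-6\sum_C(1-g(C)).
\]
\end{proposition}

\begin{proof}
\emph{An equation for $U$.} Near a triple point the invariants $x=z_1^2$, $y=z_2^2$, $z=z_3^2$, $w=z_1z_2z_3$ present $U$ as $w^2=xyz$. Along $C$ the invariants present it as $w^2=\zeta xy$ in a sum of line bundles $L_x\oplus L_y\oplus\mathcal L$ over the Riemann surface underlying $C$. Here $\zeta$ has simple zeros at the triple points. Plumbing these bundles gives a complex fourfold $A$, in which $U$ is the zero set of a section $\Phi$ of $\mathcal L^2$.

By adjunction $K_A\otimes\mathcal L^2$ restricts to the canonical bundle of $U$, so it has degree zero on $C$. Since $2\deg\mathcal L=\deg L_x+\deg L_y+k(C)$, this says that $\deg\mathcal L|_C=d(C)$.

\emph{An ambient form.} We next change $\omega$ so that near $S$ it is the restriction of a K\"ahler form on $A$. On $C$, near each triple point, replace the potential $|z_3|^2$ by its regularised maximum with $|z|^2+\kappa$, for a fixed small $\kappa>0$. This turns $\omega|_C$ into a smooth area form $\eta_C=\omega|_C+dd^c\psi_C$. Use Hermitian metrics which are standard near the triple points. Then the expressions
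\begin{align*}
\omega_A&=\eta_C+dd^c\big(|x|^2+|y|^2+|w|^2\big),\\
\psi&=\psi_C+|x|^2+|y|^2+|w|^2-|z_1|^2-|z_2|^2
\end{align*}
agree there for the three curves. After shrinking $A$ they define a K\"ahler form on $A$ and a bounded function on $U$, with $\omega_A|_U=\omega+dd^c\psi$.

Patching local generators of the ideal of $S$ gives a function $\lambda$, smooth off $S$ and tending to $-\infty$ along $S$, with $dd^c\lambda\geq-\text{const}\cdot\omega_A$ \cite[Lemma 2.1]{DP}. Cut it off to have compact support. For small $\epsilon$ the form $\omega+\epsilon\,dd^c\lambda$ is K\"ahler on $U\setminus S$. Let $\varphi$ be the regularised maximum of $\epsilon\lambda$ and $\psi-M$, with $M$ large. Then $\omega'=\omega+dd^c\varphi$ is K\"ahler on $U\setminus S$. It equals $\omega$ outside a compact subset of $U$, and equals $\omega_A$ near $S$.

\emph{The smoothing.} Choose a smooth section of $\mathcal L^2|_C$ which equals $1$ near the triple points and has $2d(C)$ simple zeros, near which it is holomorphic. Pulling these back gives a section $s$ near $S$. Let $\beta$ be a cut-off function equal to $1$ near $S$ and supported where $\omega'=\omega_A$. For small $t>0$ define $X$ by replacing $U$ with the zero set of $\Phi_t=\Phi-t\beta s$.

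Away from $S$ this is a $C^1$-small change. Near the triple points and the zeros of $s$, the zero set is a smooth complex hypersurface, of the form $w^2-xyz=t$ or $w^2-xy=tz$. Near the rest of $S$, both $|s|$ and $|\zeta|$ are bounded below. On $X$ we then have $|\partial\Phi_t|\geq\text{const}\cdot\sqrt t$, while $|\bar\partial\Phi_t|=O(t)$. So, as in \cite{Don}, the tangent spaces of $X$ are nearly complex, and $\omega_A$ and $\omega'$ combine to make $X$ a symplectic manifold.

The bundles $K_Y$ and $K_A\otimes\mathcal L^2$ glue to a line bundle on $Y\cup A$, whose restriction to $X$ is $K_X$. A trivialisation over $Y$ extends to a neighbourhood of $Y$, and this contains $X$ for small $t$. Hence $c_1(X)=0$.

\emph{Topology.} Let $N$ be a small regular neighbourhood of $S$ in $A$, and $N_t=N\cap X$. Then $X\cup N$ is homotopy equivalent to $Y$. Cut $S$ into stars about the triple points, discs about the zeros of $s$, and the remaining surfaces $C^\circ$. Up to homotopy the corresponding pieces of $N_t$ are as follows. Over $C^\circ$ it is a bundle of vanishing 2-spheres. Over a disc it is contractible. Over a star it is the Milnor fibre of $w^2-xyz$, which is the suspension of $T^2$; any two of the three vanishing spheres are a basis of its second homology.

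Van Kampen's theorem now gives $\pi_1(X)=\pi_1(Y)$. By Mayer--Vietoris, $H^j(N,N_t;\R)=0$ for $j\leq2$, and a class in degree three is determined by its values on the vanishing spheres. The value is zero for each curve with $d>0$, because of the discs. By the hypothesis and the description of the stars, it is then zero for every curve. Hence $b_2(X)=b_2(Y)$. Finally $\chi(C^\circ)=-3d(C)$, so
\[
\chi(X)-\chi(Y)=T-3\sum_Cd(C)=-8T+6\sum_C(1-g(C)).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Write $p=2b_2(K)+1+i$ and $q=2b_1(K)+2j$. Attach a chain of blocks to $O_K$. This changes neither the fundamental group nor the Betti numbers (\ref{bettiY}). Resolve a set $R$ of curves and smooth the others. If $T'$ triple points lie on no curve of $R$, Propositions \ref{resolve} and \ref{smooth} give
\begin{equation}\label{ij}
i=|R|,\qquad j=\sum_{C\in R}g(C)+4T'-3\sum_{C\notin R}(1-g(C)).
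\end{equation}
We treat three ranges, which together contain all but finitely many pairs $i,j\geq0$.

\emph{Fixed $j$ and large $i$.} Use $j$ copies of $O_3$ and any numbers of copies of $O_1$ and $O_2$, and resolve every curve. By (\ref{gcd}) all large $i$ occur.

\emph{Fixed $i$ and large $j$.} Begin the chain with $i$ copies of $O_1$. In each, resolve the vertical curve over one vertex whose facets do not meet the ports. Six horizontal spheres pass from five triple points to four, so Proposition \ref{smooth} applies. Each further block adds its number $h$ to $j$, and by (\ref{gcd}) all large $j$ occur.

\emph{Large $i$ and large $j$.} Use $O'\#O_1\#O''$, where $O'$ is $O_K$ with copies of $O_1,O_2$ attached and $O''$ is any chain. Let $D$ be the port of the middle block facing $O'$. Put in $R$ all curves meeting the part over $O'$. In the middle block these lie over the faces common to two neighbours of $D$. Add to $R$ the vertical curves over the $20$ remaining vertices which lie on three neighbours of $D$. All their triple points already lie on curves of $R$.

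Any other vertical curve of the middle block loses at most one of its three triple points. Any other face $f$ of this block lies in a facet $F$ not adjacent to $D$. It loses a triple point at a vertex only if the two sides there are cut out by neighbours of $D$. The common neighbours of $F$ and $D$ are pairwise adjacent, so this happens at most once. When it does, $f$ does not meet the opposite port, and its curve is a sphere with four remaining triple points. So Proposition \ref{smooth} applies.

By (\ref{ij}), $i$ is a constant plus the sum of $n-94$ over the blocks of $O'$, and $j$ is a constant plus the sum of $h$ over the blocks of $O''$. By (\ref{gcd}) all large values occur independently. \qed

\section{Torus fibrations over a sphere of zero area}\label{fibrations}

\subsection{The monodromy}

Fix an odd integer $m\geq7$. Let $\mathcal O=\Z[\theta]$, where $\theta^2=m\theta-m$, with conjugation $\bar\theta=m-\theta$. Then $\theta\bar\theta=m$, and $1-\theta$ is a unit of norm one. Let $L$ be the free $\mathcal O$-module with basis $u,v$. Put $V=L\otimes\R$ and $\T=V/L$.

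Define $U_1=1+N_1$ and $U_2=1+N_2$ on a $\Z$-basis of $L$ by
\begin{align*}
N_1&\colon(u,\ \bar\theta v,\ \theta u,\ v)\mapsto(0,\ 0,\ mu,\ \bar\theta v),\\
N_2&\colon(u,\ \bar\theta v,\ \theta u,\ v)\mapsto(-\theta u,\ -mv,\ 0,\ 0).
\end{align*}
One checks that $U_2U_1$ is multiplication by $1-\theta$. Define $U_1',U_2'$ by the same formulae in the $\mathcal O$-basis
\[
u'=u+(2-\bar\theta)v,\qquad v'=(1-\theta)\big((2-\theta)u+(5-m)v\big).
\]
Put $U_3=(U_2')^{-1}$ and $U_4=(U_1')^{-1}$, so that $U_4U_3U_2U_1=1$.

Write $U_i=1+N_i$ and $W_i=L\cap\ker N_i$. Then $L=W_1\oplus W_2=W_3\oplus W_4$. A $U_i$-invariant 2-form $\Omega$ on $V$ vanishes on $W_i$, and determines a symmetric form $B_i$ there by
\[
B_i(w,N_ix)=\Omega(w,x).
\]
A fixed point $[x]\in\T$ of $U_i$ has a \emph{label} $\lambda_i=[-N_ix]\in W_i/N_iL$.

\begin{lemma}\label{monodromy}
\begin{enumerate}
\item The 2-forms invariant under all the $U_i$ have a basis $\Omega,\Omega'$ with the following property. In suitable integral coordinates on $W_i$, we have $N_iL=\{n_1+n_2\equiv0\bmod m\}$ and, for both forms,
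\[
B_i(n,n)=\alpha_in_1^2+\beta_in_2^2+\gamma_i(n_1+n_2)^2.
\]
All coefficients are positive, except that $\gamma_2=0$ for $\Omega$.
\item Identify $W_i/N_iL$ with $\Z_m$ by $n_1+n_2$. On the common fixed points of the $U_i$, the map $(\lambda_3,\lambda_4)$ is a bijection onto $\Z_m^2$, and $\lambda_1=\epsilon_4\lambda_4-\epsilon_3\lambda_3$ for units $\epsilon_3,\epsilon_4$.
\item $V$ is the $\Omega$-orthogonal sum of two invariant symplectic planes.
\end{enumerate}
\end{lemma}

\begin{proof}
A 2-form invariant under $1-\theta$ is the coefficient of $\theta$ in a Hermitian form with values in $\mathcal O\otimes\R=\R\oplus\R\theta$. We take this conjugate-linear in the first variable. It is invariant under $U_1$ and $U_2$ exactly when $\langle u,v\rangle=b\theta$ with $b$ real. Put $a=\langle u,u\rangle$ and $c=\langle v,v\rangle$. In the bases $(u,\bar\theta v)$ and $(\theta u,v)$,
\begin{align*}
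B_1&=b(x_1+x_2)^2+(c-b)x_2^2+(a/m-b)x_1^2, & N_1L&=\{x_1\equiv0\},\\
B_2&=b(x_1+x_2)^2+(a-b)x_1^2+(c/m-b)x_2^2, & N_2L&=\{x_2\equiv0\}.
\end{align*}
With $z=a-(m-5)c$, a direct calculation gives
\begin{gather*}
\langle u',u'\rangle=z-c,\qquad \langle v',v'\rangle=-(m-4)z-(m-5)c,\\
\langle u',v'\rangle=(1-\theta)\big((2-\theta)z+b\theta\big).
\end{gather*}
The last is a real multiple of $\theta$ exactly when $mb=(m-2)z$. So the invariant forms make up a two-dimensional space.

Take $z=m$ and $b=m-2$. Then $B_4$ and $B_3$ are given by the formulae for $B_1$ and $B_2$ with $(a,b,c)$ replaced by
\[
\big(c-m,\ 2,\ (m-5)c+m(m-4)\big).
\]
Part 1 follows on taking $c=m(m-2)$ for $\Omega$ and $c=m(m-2)+1$ for $\Omega'$.

A common fixed point is killed by $\theta$, so it has the form $\bar\theta(ru'+sv')/m$ with $r,s\in\Z_m$. Modulo $\theta$ we have $u'\equiv u+2v$ and $v'\equiv2u+5v$. The formulae for the $N_i$ show that all these points are fixed, with labels $r+2s$, $2r+5s$, $s$, $r$ up to signs. As $m$ is odd, part 2 follows.

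Finally, $\Omega^{-1}\Omega'$ commutes with the $U_i$ and is not scalar. On $W_1\otimes\R$ and $W_2\otimes\R$ it is self-adjoint for a definite form, so it is diagonalisable over $\R$. Its eigenspaces give part 3.
\end{proof}

\subsection{Toric caps}\label{caps}

Remove four disjoint open discs $\Delta_i$ from $S^2$. Over the complement take the flat $\T$-bundle $X_0$ with monodromy $U_i$ around $\partial\Delta_i$. The form $\Omega$ defines a closed 2-form $\omega_0$ on $X_0$, whose kernel is the horizontal distribution. We cap off each boundary component using a symplectic version of Mumford's construction \cite{M}. The index $i$ is dropped for the moment.

Let $\phi$ be the $W$-component of $x\in V$ in the splitting above, and put $y=-BNx$. Then $\Omega=dy\wedge d\phi$ and $U(y,\phi)=(y,\phi-B^{-1}y)$. Put
\[
Q(y)=\tfrac12\,y\cdot B^{-1}y=\tfrac12\,\Omega(Nx,x).
\]
Choose $f\colon\Z_m\to[0,\infty)$ with $\gamma+f''\geq0$, where $f''(j)=f(j+1)-2f(j)+f(j-1)$. Consider the polyhedron
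\[
\mathcal P=\big\{(y,t)\in\R^3:\ t\geq n\cdot y-\tfrac12B(n,n)-f(n_1+n_2)\text{ for all }n\in\Z^2\big\}.
\]
Equivalently, it is given by
\[
t-Q(y)\geq-H(y),\qquad H(y)=\min_n\big(Q(y-Bn)+f(n_1+n_2)\big).
\]
The function $H$ is non-negative and descends to $\T$. Its zeros are the fixed points of $U$ whose labels are zeros of $f$. Near such a zero, $H=Q(y-Bn)$.

The toric space of $\mathcal P$ has symplectic form $\omega=dy\wedge d\phi+dt\wedge d\tau$, with angles in $\R/\Z$. The lattice $NL$ acts on it freely and symplectically, an element $\nu$ acting by
\[
(y,t,\phi,\tau)\mapsto\big(y+B\nu,\ t+\nu\cdot y+\tfrac12B(\nu,\nu),\ \phi-\tau\nu,\ \tau\big).
\]
We pass to the quotient.

The polyhedron is dual to the tiling of $\R^2$ by unit squares, in which the diagonals on the line $n_1+n_2=j$ are drawn when $\gamma+f''(j)>0$. Modulo $NL$ there is one vertex and one square for each $j\in\Z_m$. The vertex gives an immersed toric divisor $D_j$. An undivided square gives a node. A divided square gives two smooth fixed points, joined by a sphere $C_j$ of area $\gamma+f''(j)$ with normal bundle $\mathcal O(-1)^{\oplus2}$.

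Choose a smooth function $\tilde H(y)$ on $\T$ with $0\leq\tilde H\leq H$, which has the same zeros as $H$ and equals $H$ near them. Put $\ell=t-Q+\tilde H$. The \emph{cap} is the region $\ell\leq1$. On it choose a smooth function $\rho(y,t)$ such that:
\begin{enumerate}
\item $\rho=t-Q$ on $\partial\mathcal P$ and near its edges;
\item $\rho$ vanishes to infinite order along $\ell=1$;
\item $\partial\rho/\partial t>0$ wherever $\ell<1$ and $H>0$;
\item $\rho=-k(\ell)H$ near the zeros of $H$, for a fixed function $k$ decreasing from $k(0)=1$ to $k(1)=0$.
\end{enumerate}
These conditions are convex and can be met locally in $y$, so $\rho$ exists. Set
\[
\omega_0=dy\wedge d\phi+d(Q+\rho)\wedge d\tau.
\]
This is smooth by the first condition, and $\omega_0^3=(\partial\rho/\partial t)\,\omega^3$. Along $\ell=1$ it agrees to infinite order with $dy\wedge d(\phi+\tau B^{-1}y)$. This is the form of the flat bundle with monodromy $U$, with flat coordinates $(y,\phi+\tau B^{-1}y)$. We regard $(\ell,\tau)$ as action-angle coordinates on $\Delta$ and glue the cap to $X_0$.

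Doing this four times gives a compact space $\bar X$, smooth apart from its nodes, with a closed form $\omega_0$ satisfying $\omega_0^3\geq0$. The form is degenerate exactly on the set $\mathcal D$ consisting of $X_0$ and the loci $H_i=0$ in the caps. A neighbourhood of $\mathcal D$ has a submersion $\pi$ to $S^2$. Near a zero $y=Bn$ of $H$, the functions $y'=y-Bn$ and $\phi'=\phi+\tau n$ are smooth fibre coordinates over all of $\Delta$, and
\begin{equation}\label{coupling}
\omega_0=dy'\wedge d\phi'+d\big((1-k(\ell))\,Q(y')\,d\tau\big).
\end{equation}
So along $\mathcal D$ the kernel of $\omega_0$ is a plane field $\mathcal K$, which projects isomorphically to $TS^2$.

Let $Z$ be the set of common fixed points $z$ with $f_i(\lambda_i(z))=0$ for all $i$. For $z\in Z$ the flat section through $z$ closes up in all four caps. It gives a sphere $\Sigma_z\subset\mathcal D$ tangent to $\mathcal K$.

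\subsection{Collapsing the sections}

A linear symplectic connection on a vector bundle has a \emph{coupling form}. In a local trivialisation this is $\Omega+d\mathcal A$, where $\mathcal A$ is the connection 1-form, with values in quadratic Hamiltonians. By (\ref{coupling}), $\omega_0$ is a coupling form near each $\Sigma_z$. The functions $Q_i$ respect the splitting of Lemma \ref{monodromy}, so the connection is a sum of two $\SL(2,\R)$-connections.

\begin{lemma}\label{node}
Let $E\to S^2$ be a sum of two $\SL(2,\R)$-bundles with connections, each with Euler number of absolute value at most one. Suppose the coupling form is symplectic off the zero section. Then the complement of the zero section is isomorphic, as a symplectic cone, to $T^*S^3\setminus S^3$.
\end{lemma}

\begin{proof}
Let $r\in[0,1]$ and $\tau$ be latitude and longitude. Parallel transport along meridians puts the form into the shape $\Omega+d(A_{r,\tau}\,d\tau)$, with $A_{0,\tau}=0$. Non-degeneracy says that the curvature $\partial_rA$ is definite, say positive. The clutching loop is generated by $A_{1,\tau}$. So in each factor it is a \emph{positive} loop, one generated by positive definite Hamiltonians. It therefore has non-zero winding number, and by hypothesis winds exactly once. Conversely, the positively curved connections of this shape with a given positive clutching loop form a non-empty convex set.

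Homotopic positive loops in $\SL(2,\R)$ are homotopic through positive loops \cite{Sl}. Indeed, write the first row of a matrix in $\SU(1,1)$ as $(e^{i\xi}\sec\eta,\,e^{i\zeta}\tan\eta)$, with $0\leq\eta<\pi/2$. Positive paths are the future-directed timelike paths of $-d\xi^2+d\eta^2+\sin^2\eta\,d\zeta^2$, and scaling $\eta$ to zero keeps them timelike.

We can thus deform $E$, through symplectic cones, to the case where both loops are rigid rotations. By Gray's theorem the cone does not change. It is now toric, with moment cone
\[
\{\mu_1\geq0,\ \mu_2\geq0,\ 0\leq s\leq\mu_1+\mu_2\}.
\]
This is the node, whose smooth part is $T^*S^3\setminus S^3$ \cite[\S2]{STY}.
\end{proof}

\begin{proposition}\label{surgery}
Let $X^\circ$ be the complement in $\bar X$ of the nodes and the spheres $\Sigma_z$, $z\in Z$. There is a symplectic form $\omega_0+\epsilon\,d\beta$ on $X^\circ$ which equals $\omega_0$ on the fibres of $X_0$ and near the spheres $C_j$. Adding a Lagrangian 3-sphere at each end of $X^\circ$ gives a compact symplectic manifold $X$.
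\end{proposition}

\begin{proof}
We spread positivity along the leaves of $\mathcal K$, much as one does for confoliations \cite{ET}. Fix $b\in S^2$. Join $b$ to each open disc $\Delta_i$ not containing it, by arcs which are disjoint except at $b$ and cross no further discs. Over a thin neighbourhood of the $i$th arc use flat coordinates; these are defined near $\mathcal D$ over the punctured discs too. If $b$ is the centre of a disc, write them as $(y,\phi'+\tau B^{-1}y')$ and replace $\tau$ near $b$ by a smooth function. This changes nothing on $\mathcal D$.

In these coordinates $\tilde H_i$ is a function which is constant along $\mathcal K$ and vanishes on $\mathcal D$ over $\Delta_i$. Choose a 1-form $a_i$ supported near the arc, with $da_i\geq0$ outside $\Delta_i$ and $da_i>0$ at $b$. For $\beta_b=\sum\tilde H_i\,\pi^*a_i$ we have
\[
d\beta_b|_{\mathcal K}=\sum\tilde H_i\,\pi^*da_i\geq0.
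\]
Over a neighbourhood of $b$, equality holds only on leaves which close up in all four caps, that is, on the $\Sigma_z$. Sum finitely many of the $\beta_b$ and cut off away from $\mathcal D$. This gives $\beta$ with $\omega_0^2\wedge d\beta>0$ on $\mathcal D\setminus\bigcup\Sigma_z$.

For small $\epsilon>0$, the form $\omega_0+\epsilon\,d\beta$ is therefore symplectic outside any given neighbourhood of the $\Sigma_z$. Near $\Sigma_z$ each $\tilde H_i$ is the quadratic form $Q_i$. So the perturbed form is again the coupling form of a sum of two $\SL(2,\R)$-connections. It is homogeneous under dilation of the fibres, so being symplectic on a shell around $\Sigma_z$ makes it symplectic on a punctured neighbourhood.

The Euler numbers can be computed using $\omega_0$. Its clutching loop is homotopic to the concatenation of the four shears $1+sN_i$, $0\leq s\leq1$. In each plane a shear turns every ray through less than $\pi$, so the winding number has absolute value less than two. By Lemma \ref{node} the end at $\Sigma_z$, like the end at a node, is a punctured neighbourhood of the zero section of $T^*S^3$. We fill in these zero sections.
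\end{proof}

\section{The topology of the simply-connected examples}\label{topology}

Let $\hat X$ be the space built in \S\ref{caps} from $\Omega'$ and $f_i=0$, and let $\omega_0'$ be its closed 2-form. All squares are divided, so $\hat X$ is smooth and $\chi(\hat X)=8m$. Write $D_{i,j}$ and $C_{i,j}$ for the divisors and spheres in the $i$th cap.

Interpolating linearly between the two sets of data shows that $\bar X$ is obtained topologically from $\hat X$ by collapsing those $C_{i,j}$ with $\gamma_i+f_i''(j)=0$. So $X^\circ$ is the complement in $\hat X$ of these spheres and the $\Sigma_z$. We call them the \emph{collapsed spheres}.

\subsection{The fundamental group}

The group $\pi_1(\hat X)$ is generated by $L$ and the four boundary loops of the zero section of $X_0$. A $T^3$-orbit in the $i$th cap is null-homotopic. This kills $W_i$ and the $i$th loop. Since $L=W_1\oplus W_2$, we get $\pi_1(\hat X)=1$. Removing or adding submanifolds of codimension at least three does not affect the fundamental group, so $\pi_1(X)=1$.

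\subsection{The second cohomology and the first Chern class}

Cohomology is taken with real coefficients. We have $H^2(X^\circ)=H^2(\hat X)$. By the exact sequence of the pair $(X,X^\circ)$, the space $H^2(X)$ is the subspace of classes vanishing on the collapsed spheres.

For functions $g_i\colon\Z_m\to\R$ let $[g]\in H^2(\hat X)$ be Poincar\'e dual to $\sum g_i(j)D_{i,j}$. The toric description gives
\begin{equation}\label{pairing}
\langle[g],C_{i,j}\rangle=g_i''(j),\qquad \langle[g],\Sigma_z\rangle=\sum_ig_i(\lambda_i(z)).
\end{equation}
Moreover $\sum_jD_{i,j}$ is homologous to the fibre $\T$. So $[g]=0$ exactly when the $g_i$ are constants with sum zero.

\begin{proposition}\label{cohomology}
Suppose $Z$ is non-empty. Then $H^2(X)$ is the direct sum of $\R[\omega_0]$ and the space of classes $[g]$ which vanish on the collapsed spheres. Moreover $c_1(X)=0$.
\end{proposition}

\begin{proof}
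We first show that a class $\xi\in H^2(\hat X)$ vanishing on $\T$ has the form $[g]$. Its restriction to $X_0$ comes from a 1-cocycle on the fundamental group of the four-holed sphere, with values in $V^*$. Since $\xi$ vanishes on the $T^3$-orbits, the value of this cocycle on the $i$th boundary loop lies in the annihilator $W_i^\perp$. The relation between the four loops presents such cocycles as the kernel of a map $\bigoplus W_i^\perp\to V^*$. This map is onto, because $W_1^\perp+W_2^\perp=V^*$. So the kernel has dimension four. The coboundaries lie in it and also have dimension four, as $V^*$ has no invariant vectors. Thus $\xi$ vanishes on $X_0$, which is a deformation retract of the complement of the divisors. It follows that $\xi=[g]$.

The restriction of any class to $\T$ is an invariant 2-form. By Lemma \ref{monodromy}, every class in $H^2(\hat X)$ is therefore $r[\omega_0]+r'[\omega_0']+[g]$. Since $\gamma_2=0$, all the $C_{2,j}$ are collapsed. Both $[\omega_0]$ and $[g]$ vanish on $\sum_jC_{2,j}$, while $[\omega_0']$ is positive on it. So a class in $H^2(X)$ has $r'=0$. As $[\omega_0]$ vanishes on every collapsed sphere, the first claim follows.

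The fibre $\T$ is a symplectic torus with trivial normal bundle, and removing the points of $Z$ does not change its second homology. So $c_1(X)=[g]$ for some $g$. This class vanishes on the surviving $C_{i,j}$, by their normal bundles, and also on the collapsed spheres. By (\ref{pairing}) the $g_i$ are constants with sum zero. Finally $H^2(X;\Z)$ is torsion-free, because $X$ is simply connected.
\end{proof}

\subsection{Proof of Theorem \ref{simply}}

Write $q=2k$ and take $m$ odd with $m\geq\max(4k+7,p+2)$. Put
\[
J=\{0,2,4,\dots,m-1\}\cup\{3,7,\dots,4k+3\}\subset\Z_m.
\]
For a non-empty set $I\subset\Z_m$ let $f_I$ be the function which equals $\frac12(j-j')(j''-j)$ between consecutive elements $j',j''$ of $I$. Its zero set is $I$. Also $1+f_I''$ is positive on $I$ and zero elsewhere. Choose $I\supset\{0,1,2\}$ with $p+2$ elements, and set
\[
f_1=\tfrac12\gamma_1\big(f_{\{0,1,2\}}+f_I\big),\qquad f_2=0,\qquad f_3=\gamma_3f_{\epsilon_3^{-1}J},\qquad f_4=\gamma_4f_{\epsilon_4^{-1}J}.
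\]
Then $p+2+2|J|$ of the $4m$ spheres $C_{i,j}$ survive. By Lemma \ref{monodromy}, the coordinates $a=\epsilon_3\lambda_3$, $b=\epsilon_4\lambda_4$ identify $Z$ with
\[
\{(a,b)\in J\times J:\ b-a\in\{0,1,2\}\}.
\]
The three differences occur $|J|$, $2k+3$ and $(m-1)/2$ times. So $|Z|=2|J|+k+1$.

We now find the classes $[g]$ in $H^2(X)$. Vanishing on the collapsed $C_{i,j}$ means that $g_2$ is constant, and that $g_1,g_3,g_4$ interpolate linearly between arbitrary values on $I$, $\epsilon_3^{-1}J$, $\epsilon_4^{-1}J$. Regard the last two sets of values as functions on $J$. Vanishing on the sections means
\[
g_1(b-a)+g_2+g_3(a)+g_4(b)=0\qquad\text{for }(a,b)\in Z.
\]
Subtracting the equation for $(a,a)$ gives $g_4(b)-g_4(a)=\delta_{b-a}$, where $\delta_j=g_1(0)-g_1(j)$. The elements $2,3,4$ of $J$ give $\delta_2=2\delta_1$. The circuit $0,2,\dots,m-1,0$ gives $\frac{m-1}2\delta_2+\delta_1=0$. Hence $\delta_1=\delta_2=0$. So $g_3$, $g_4$ and the restriction of $g_1$ to $\{0,1,2\}$ are constant, and the four constants sum to zero.

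What remains free are the $p-1$ other values of $g_1$ on $I$. By Proposition \ref{cohomology}, $b_2(X)=p$.

There are $4m-p+k-1$ collapsed spheres. Replacing one by a 3-sphere lowers the Euler characteristic by two. So $\chi(X)=2+2p-2k$, and $b_3(X)=2k=q$.

Finally let $p=1$. The values $\Omega(u,v)=m-2$ and $\Omega(u',v')=-2$ are coprime. So a generator of $H^2(X;\Z)$ is a non-zero integer multiple of $[\omega_0]$. The absolute value of its cube is a homotopy invariant, and is at least the integral of $\omega_0^3$ over the second cap. This integral is
\[
6\int H_2\,dy=\tfrac14\,m\,\alpha_2\beta_2(\alpha_2+\beta_2),
\]
which tends to infinity with $m$. \qed

\section{Concluding remarks and questions}

Suppose that $K$ is rationally acyclic, as can be arranged for any finite cyclic group. Then the quadrant in Theorem \ref{main} is the whole range $p\geq1$, $q\geq0$, and only finitely many pairs are left undecided. For non-trivial groups we have not been able to remove these exceptions.

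\begin{question}
Does every pair in the quadrant of Theorem \ref{main} occur?
\end{question}

Nor do we claim that the corner of the quadrant is optimal for every group. Hopf's exact sequence gives the necessary condition $b_2\geq b_2(G)$, whereas the construction needs $b_2\geq2b_2(K)+1$.

\begin{question}
What is the least second Betti number of a symplectic Calabi--Yau 6-manifold with a given fundamental group?
\end{question}

\end{document}
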